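# The optimal constant in the Komlós–Major–Tusnády approximation for random walks with arbitrary skewness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorem of Komlós, Major and Tusnády couples $n$ steps of a random walk with a Brownian motion up to an error of order $\log n$. We determine the optimal constant in front of $\log n$, with no condition on the third moment of the steps. The constant is an explicit functional of the Cramér rate function and coincides with the lower bound given by the Erdős–Rényi law. The result covers lattice laws and laws with a bounded density, under an exponential moment assumption. For centered Bernoulli($p$) variables, the constant is $\max(p,1-p)/4$. The main difficulty is that skewness creates an error at each of about $\log n$ scales. A nonnegative quadratic form is used to keep the accumulated error below the Erdős–Rényi bound.

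## 1. Introduction

Let $X,X_1,X_2,\dots$ be independent and identically distributed with mean 0 and variance 1, and let $S_k=X_1+\dots+X_k$. Given a standard Brownian motion $W$ on the same probability space, put
$$\Delta_n=\max_{k\le n}|S_k-W(k)|.$$
When $X$ has a finite moment generating function near the origin, Komlós, Major and Tusnády (1975, 1976) constructed a coupling with $\Delta_n=O(\log n)$. By Bártfai (1966), this order cannot be improved unless $X$ is normal. The Erdős–Rényi (1970) law of large increments gives a quantitative form of the obstruction; see Csörgő and Révész (1981). This work is about the best constant in front of $\log n$.

Other proofs of the upper bound were given by Chatterjee (2012) and Krishnapur (2020) for the simple walk, and by Bhattacharjee and Goldstein (2016) for finitely supported laws with vanishing third moment. Explicit inequalities are due to Bretagnolle and Massart (1989) for the empirical process, and to Waudby-Smith, Larsson and Ramdas (2025) and Ye and Austern (2025) for partial sums. The last authors use them to calibrate online change-point detection. None of these works identifies the optimal constant. Closest to our question, Huang, Lin, Wang and Pang (2026) show that monotonicity alone forces a constant of at least $1/4$ for empirical and Poisson processes. They prove that this value is sharp for a relaxed problem, but do not construct a coupling that attains it.

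We prove that the Erdős–Rényi bound is attained, whatever the value of $\kappa=\mathbb EX^3$. The role of $\kappa$ can be seen in the dyadic construction. At each scale, the conditional quantile coupling makes an error $\kappa YZ/4$, where $Y$ and $Z$ are standard normal. These errors add up to a multiple of $\log n$, which competes with the Erdős–Rényi bound.

Our proof moves the Brownian law continuously to the law of the walk, in the manner of Moser (1965) and McCann (1997). The velocity of this motion may be changed by any divergence-free field, a freedom that also underlies the nongradient method of Varadhan (1993). We use it to let the error grow by at most $|\kappa|/6$ per unit of logarithmic scale, in a direction of our choice. The direction is selected from the error already accumulated, and rare large increments are treated separately.

Section 2 contains the main theorem and examples. Section 3 reduces the upper bound to two propositions on an interpolating family. Section 4 describes the local velocities from which the interpolation is built. The proofs of these intermediate results are given in the appendices.

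## 2. The optimal constant

After stating the result, we prove its easy half and evaluate the constant for three classical laws.

### 2.1. Assumptions and main result

Let $\Lambda(t)=\log\mathbb Ee^{tX}$ and $I(x)=\sup_t\{tx-\Lambda(t)\}$. We make two assumptions.

**(A1)** The interval $\{t:\Lambda(t)<\infty\}$ is open and unbounded.

**(A2)** The law of $X$ is lattice or has a bounded density.

Assumption (A1) holds for bounded, Poisson and gamma variables. For $z>0$ (resp. $z<0$), let $g(z)$ be the largest (resp. smallest) $x$ with $I(x)\le z^2/2$, and define
$$c=\sup_{z\ne0}\frac{|g(z)-z|}{z^2}.$$
We have $g(z)=z+\kappa z^2/6+O(|z|^3)$ near 0, and $|g(z)|=O(z^2)$ at infinity. Hence
$$|\kappa|/6\le c<\infty.\tag{2.1}$$

**Theorem 2.1.** *Assume (A1) and (A2).*

1. *For every $\eta>0$ and every sequence of couplings, $\mathbb P\{\Delta_n\le(c-\eta)\log n\}\to0$.*
2. *There are couplings such that $\mathbb E\Delta_n\le\{c+o(1)\}\log n$.*

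*Consequently, $\inf\mathbb E\Delta_n/\log n\to c$, the infimum being over all couplings. For the couplings in part 2, $\Delta_n/\log n\to c$ in $L^1$.*

Part 1 is the classical Erdős–Rényi argument. Fix $z>0$ and let $k=\lfloor2z^{-2}\log n\rfloor$. Chernoff's bound, and Cramér's theorem applied to disjoint windows, give
$$k^{-1}\max_{i\le n-k}(S_{i+k}-S_i)\to g(z)$$
in probability. The limit for $W$ is $z$, and the two maxima differ by at most $2\Delta_n$. Minima handle $z<0$, and part 1 follows. The new statement is part 2.

### 2.2. Examples

Let $X$ be a standardized Bernoulli($p$) variable with $p\le q=1-p$. Compare the second derivative in $r$ of the relative entropy of $r$ with respect to $p$ with that of $2(\sqrt r-\sqrt p)^2/q$. This comparison and its mirror image give
$$-\tfrac14\sqrt{p/q}\,z^2\le g(z)-z\le\tfrac14\sqrt{q/p}\,z^2,$$
with equality on the right at $z=-2\sqrt{p/q}$. Thus $c=\frac14\sqrt{q/p}$, which is $\max(p,q)/4$ before standardization.

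For a centered Poisson(1) variable, $0\le g(z)-z\le z^2/4$ with equality at $z=-2$, so $c=1/4$. For a centered standard exponential variable, $0\le g(z)-z\le z^2/2$ and $g(z)\sim z^2/2$ as $z\to\infty$, so $c=1/2$.

## 3. An interpolation between the two processes

We now construct random paths $\mathbb X_\theta$, $\theta\in[0,1]$, such that $\mathbb X_0$ is Brownian and $\mathbb X_1$ is close to the walk. Replacing $X$ by $-X$ if necessary, we assume $\kappa\ge0$.

### 3.1. Scaling and regularization

Fix $\eta\in(0,1)$, let $\lambda=\log n$, and **divide both time and space by $\lambda$**. The target error is then $c$.

By (A1) and Chernoff's bound, there is $\delta>0$ such that the following holds with probability $1-O(n^{-2})$. Over all runs of at most $\delta\lambda$ consecutive steps among the first $2n$, the scaled increments of $W$ lie in $[-\eta,\eta]$, and those of $S$ are all at least $-\eta$ or all at most $\eta$.

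A *cell* consists of $\lfloor\delta\lambda\rfloor$ steps. We write $\delta$ also for its scaled length, which converges; all estimates are uniform in this harmless variation. A *base interval* consists of $m$ cells and has length $A=m\delta$. We use the smallest power of two of base intervals that covers $n$ steps, and call the total length $T$.

Under (A1), $I$ is smooth and strictly convex in the interior of its domain, and at each end of this interval $I$ or $|I'|$ tends to infinity. Given $R_0\ge20/\eta$, choose $x_-<0<x_+$ in the interior such that, for each sign,
$$I(x_\pm)\ge10/\delta\quad\text{or}\quad|I'(x_\pm)|\ge R_0.\tag{3.1}$$
Let $J$ be smooth and equal to $I$ on $[x_-,x_+]$, with $J''$ positive everywhere and constant near $\pm\infty$. Let $g_J$ be the inverse of $x\mapsto\operatorname{sign}(x)\sqrt{2J(x)}$, and set
$$h(z)=g_J(z)-z,\quad g_\theta(z)=z+\theta h(z),\quad I_\theta=\tfrac12(g_\theta^{-1})^2,\quad h_\theta=h\circ g_\theta^{-1}.$$
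Then $I_0(x)=x^2/2$ and $I_1=J$.

From now on, $C$ and $O(\cdot)$ denote constants depending only on the law of $X$, $\eta$, $\delta$ and $J$. The symbol $o(1)$ refers to $n\to\infty$ with all other parameters fixed, uniformly in $\theta$.

We have $I_\theta''\circ g_\theta=(g_\theta'-zg_\theta'')/g_\theta'^3$, and the numerator is affine in $\theta$. It follows that
$$C^{-1}\le I_\theta''\le C,\qquad|I_\theta'''|+|h_\theta''|\le C,\qquad\partial_\theta I_\theta=-h_\theta I_\theta'.\tag{3.2}$$
Also $I_\theta'(x)=x+O(x^2)$ and $h_\theta(x)=\kappa x^2/6+O(|x|^3)$.

For $z^2\le8/\delta$, either $g_J(z)=g(z)$, or both lie within $4/(\delta R_0)$ of $x_\pm$. Taking $R_0$ large, we obtain
$$|h_\theta(x)|\le2(c+\eta)I_\theta(x)\qquad\text{whenever }\delta I_\theta(x)\le4.\tag{3.3}$$

### 3.2. The interpolating family

Let $\mathcal Y$ be the space of functions on $[0,A]$ that vanish at both ends and have a constant slope $y_k'$ on each cell. Equip it with $\|y\|^2=\sum_k\delta y_k'^2$, so that $\|y\|_\infty\le\sqrt A\|y\|$. Put
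$$U_\theta(y;s)=\sum_k\delta\{I_\theta(s+y_k')-I_\theta(s)\}.$$
Since $\sum y_k'=0$, both $U_\theta$ and $\langle\nabla U_\theta,y\rangle$ are comparable to $\|y\|^2$, and $|\partial_sU_\theta|\le C\|y\|^2$.

For $\xi\in\mathcal Y$, let $y=\Phi_\theta(\xi;s)$ be the positive multiple of $\xi$ such that $U_\theta(y;s)=\|\xi\|^2/2$. The Hessian of $U_\theta$ at 0 is scalar. The implicit function theorem in polar coordinates therefore shows that $\Phi$ has locally Lipschitz first derivatives and that $D_\xi\Phi$ is invertible. Differentiating the defining relation gives
$$\|\partial_s\Phi\|_\infty+\|D_\xi\Phi\,\xi\|_\infty\le C\sqrt A\|\xi\|.\tag{3.4}$$

Let $w$ be the scaled Brownian motion, interpolated linearly on the base intervals, and let $s_r$ be its slope on the $r$th of them. Let the $\xi_r\in\mathcal Y$ be independent of $w$ and of each other, with law $N(0,\lambda^{-1}\mathrm{Id})$.

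For an interval $B$, let $Y_B$ be the increment of $w$ on $B$ divided by $\sqrt{|B|}$. Let $Z_B$ be the increment on its left half minus that on its right half, divided by $\sqrt{|B|}$. Define
$$e(w)=\frac\kappa4\sum_BY_BZ_B\,\mathrm{tent}_B,\qquad\mathbb X_\theta=w+\theta e(w)+\sum_r\Phi_\theta(\xi_r;s_r).$$
The first sum is over the dyadic subintervals of $[0,T]$ longer than $A$, and $\mathrm{tent}_B$ has height one. The $r$th term of the last sum is placed on the $r$th base interval. On the grid of cells, $\mathbb X_0$ is the scaled Brownian motion. Below, $\|\cdot\|_\infty$ is the maximum over this grid.

**Proposition 3.1.** *If $A$ is large enough, the scaled walk and $\mathbb X_1$ can be coupled so that $\mathbb E\|S-\mathbb X_1\|_\infty\le3\eta+o(1)$.*

**Proposition 3.2.** *If $A$ is large enough, $\mathbb X_1$ and $\mathbb X_0$ can be coupled so that $\mathbb E\|\mathbb X_1-\mathbb X_0\|_\infty\le(c+\eta)(1+\eta)+9\eta+o(1)$.*

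These propositions are proved in Appendices A and D. They imply part 2 of Theorem 2.1. Glue the two couplings, and complete $S$ and $W$ inside the cells according to their conditional laws. By the choice of $\delta$, this increases the maximal error by at most $2\eta$, outside an event that contributes $o(1)$ to the expectation. Then let $\eta\to0$ slowly.

## 4. Velocities on a block

This section provides the local ingredients for Proposition 3.2.

### 4.1. Admissible velocities

Collect the independent $N(0,1/\lambda)$ coordinates of $(w,\xi)$ in a vector $\zeta$. For a vector field $V$, let $\operatorname{div}^*V=\lambda\langle V,\zeta\rangle-\operatorname{div}V$. Then $\mathbb E[Df\cdot V]=\mathbb E[f\operatorname{div}^*V]$.

A *block* is a union of $b$ consecutive intervals of length $\ell$, called its *children*, each made of base intervals. It is *basic* if $\ell=A$. Let $z_k$ be the variable $Y_B$ of the $k$th child, and let $Y=b^{-1/2}\sum z_k$.

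A *velocity* is a continuous function $F$ on the block that vanishes at both ends. It is affine on each child, or on each cell if the block is basic. Write $F_i$ for its value after $i$ children and $\Delta F_k=F_k-F_{k-1}$. For a basic block, let $F^{(r)}\in\mathcal Y$ be the difference between $F$ and its chord on child $r$. We associate with $F$ the vector field given by
$$\dot z_k=\Delta F_k/\sqrt\ell\qquad\text{and, for basic blocks,}\qquad\partial_\theta\Phi+D_\xi\Phi\,\dot\xi_r=F^{(r)}.$$
This field does not move $Y$ or anything outside the block.

For an interval $B$, put $H(B)=\frac{\kappa\lambda}6|B|^{-1/2}(Y_B^3-3Y_B/\lambda)$. We call $F$ *admissible* if its field has divergence
$$\sum_{\text{children}}H(B)-H(\text{block}).$$
Suppose that $\dot\xi=0$ and that the $\Delta F_k$ are centered quadratic forms in $z$. By the recursion for Hermite polynomials, $F$ is admissible as soon as
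$$\sum_kz_k\Delta F_k=\frac\kappa6\Big(\sum_kz_k^3-b^{-1/2}Y^3\Big).\tag{4.1}$$
Each term of $e(w)$ satisfies (4.1) with $b=2$.

### 4.2. One-sided solutions

In the next lemma, indices are cyclic, $|k|_b$ is the distance from $k$ to $b\mathbb Z$, and $\bar z=b^{-1}\sum z_k$.

**Lemma 4.1.** *There are nonnegative quadratic forms $Q_i$ and $\check Q_i$ in $z-\bar z$, obtained from $Q_0$ and $\check Q_0$ by cyclic rotation, such that*
$$\sum_kz_k\Delta Q_k=-\sum_kz_k\Delta\check Q_k=\frac16\sum_k(z_k-\bar z)^3,\tag{4.2}$$
$$\mathbb EQ_0=\mathbb E\check Q_0\le\lambda^{-1}\big(\tfrac16\log b+C\big),\tag{4.3}$$
$$Q_0+\check Q_0\le C\sum_k\Big(\frac{1+|k-x|_b}{1+|k|_b}\Big)^{1/2}z_k^2\qquad\text{for every real }x.\tag{4.4}$$
*In particular, $Q_i+\check Q_i\le C|z|^2$.*

The proof is in Appendix B. With $R_i=\frac12\bar z\sum_{k\le i}(z_k-\bar z)$, both
$$F_i^+=\kappa(\check Q_0-\check Q_i+R_i)\qquad\text{and}\qquad F_i^-=\kappa(Q_i-Q_0+R_i)$$
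satisfy (4.1). Up to $R_i$ and the fluctuation of $\check Q_0$, the first is at most $\kappa\,\mathbb E\check Q_0$. The second has the corresponding lower bound. The factor $1/6$ in (4.3) matches (2.1), which is why no condition on $\kappa$ is needed.

### 4.3. Blocks containing a large increment

Let $a$ and $1/\rho$ be powers of two dividing $b$. The *margins* of the block are its two end portions of relative length $\rho$. Divide the block into $a$ equal parts, and let $z^\circ$ be $z$ minus its mean on each part. Put
$$\mathcal E=\tfrac12\Big(|z|^2+\sum_r\|\xi_r\|^2\Big),\qquad\mathcal E^\circ=\tfrac12\Big(|z^\circ|^2+\sum_r\|\xi_r\|^2\Big),$$
where the $\xi_r$ are included only for basic blocks.

For $\varepsilon>0$, let $\psi\in[0,1]$ be a smooth function of $(\mathcal E^\circ,\mathcal E)$. It equals 1 if $\mathcal E^\circ\ge2\varepsilon$ and $\mathcal E\le2$, and it equals 0 if $\mathcal E^\circ\le\varepsilon$ or $\mathcal E\ge3$.

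**Lemma 4.2.** *Given $\varepsilon$ and $\rho$, let $a$, then $b$, and then $A$ be large enough; for non-basic and basic blocks alike, $A$ needs to be large only in terms of an upper bound on $b$. Let $v$ be an affine function on the block with end values $v_0,v_1\in[-2c-6,2c+6]$. Take the sign $+$ if $v_0+v_1\ge0$, and $-$ otherwise. There is an admissible velocity $F$, depending measurably on $v$, such that, when $\mathcal E\le2$,*
$$v+F=(1-\psi)(v+F^\pm+u)+\psi G+o(1)\big(\mathbf 1\{\mathcal E^\circ\ge\varepsilon\}+\mathbf 1\{\text{basic}\}\big).$$
*Here $u=0$ for non-basic blocks, and $\|u\|_\infty\le C\sqrt{\mathcal E^\circ}+\eta$ for basic ones. Where $\psi>0$, the function $G$ satisfies:*

1. *$\|G\|_\infty\le C$, and $|G|\le(c+\eta)\mathcal E+\eta$ outside the margins;*
2. *for non-basic blocks, $G$ varies by at most $C\mathcal E+\eta/2$ over any child.*

*Moreover, $F$ has polynomial growth in the coordinates of the block, uniformly in $n$. The values $F_i-F_i^\pm$ are bounded uniformly in $n$ and vanish unless $\mathcal E^\circ\ge\varepsilon$.*

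The proof is in Appendix C. Property 1 says that a large increment can be used to erase the inherited error $v$, at the cost $c\mathcal E$ predicted by the Erdős–Rényi law.

## 5. Concluding remarks

Under (A1) and (A2), the only obstruction to strong approximation at the logarithmic order comes from the largest increments over windows of logarithmic length. Skewness does not raise the constant beyond this bound.

The couplings in Theorem 2.1 depend on $n$. We do not claim the same constant almost surely for a single coupling of the infinite sequences. The theorem also leaves out laws whose moment generating function is infinite far enough out in both directions, and non-lattice laws without a bounded density.

## Appendix A. Proof of Proposition 3.1

Let $p_\ell$ be the density of $S_\ell$, or its probability mass function divided by the span. Let $I_*$ be the affine continuation of $I$ outside $[x_-,x_+]$. The local limit theorem for large deviations (Richter, 1957) gives
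$$p_\ell(\ell x)=\sqrt{\frac{I''(x)}{2\pi\ell}}\,e^{-\ell I(x)}\{1+O(1/\ell)\},\tag{A.1}$$
uniformly on compact subsets of the interior of the domain of $I$, at lattice points in the lattice case. For large $\ell$ and all $x$, we also have
$$p_\ell(\ell x)\le C\ell^{-1/2}e^{-\ell I_*(x)}.\tag{A.2}$$
Both statements follow by applying the local Edgeworth expansion (Petrov, 1975, Chapter VII) to the exponentially tilted laws. In the density case, the tilted densities are bounded in some $L^q$ with $q>1$, locally uniformly in the tilt. A power of their characteristic functions is therefore integrable.

### A.1. The endpoints of the base intervals

In this subsection only, we use unscaled units, in which $Y_B$ and $Z_B$ are standard normal. We follow the dyadic scheme of Komlós, Major and Tusnády, with a modification that removes rounding errors.

Suppose that $S$ has slope $s$ on a dyadic interval $B$ of length $\ell\ge A\lambda$, where $|s|\le5\sqrt{\lambda/\ell}$. Let $d_B$ be its deviation from the chord at the midpoint, and put $\sigma^2=\ell/\{4I''(s)\}$. Write $\gamma_\sigma$ for the $N(0,\sigma^2)$ density. By (A.1), the conditional density of $d_B$ is
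$$\gamma_\sigma(d)\exp\{O((1+d^4/\sigma^4)/\ell)\},\qquad|d|\le K\sigma\sqrt\lambda,\tag{A.3}$$
for any fixed $K$ and large $A$. By (A.2) and Chernoff's bound, we may fix $K$ so that the remaining conditional mass is at most $n^{-20}$.

Define $Z_B$ by the conditional quantile transformation of $d_B$, randomized at atoms. Integrating (A.3) and using Mills' ratio, as in Mason and Zhou (2012), yields
$$|d_B-\sigma Z_B|\le C(1+|Z_B|^3)/\sqrt\ell+C\mathbf 1\{\text{lattice}\}\qquad\text{if }|Z_B|\le3\sqrt\lambda.\tag{A.4}$$
The total sum is coupled by quantiles too. Its error is $O(1+Z^2)$ on the same range, where $Z$ is the corresponding normal variable.

Let $\mathcal G$ be the event that all these normal variables are at most $3\sqrt\lambda$ in absolute value, and that $|s|\le4\sqrt{\lambda/\ell}$ on all dyadic intervals down to the base intervals. For large $A$, $\mathbb P(\mathcal G^c)=O(n^{-3})$.

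In the lattice case, we modify the construction at scales $\ell\ge\lambda^4$. At each midpoint of such an interval, add to $S$ an independent noise with triangular density, whose half-width is the span. Reveal the perturbed values level by level, and define $Z_B$ by their successive conditional quantile transformations.

Given the revealed values, each hidden value of $S$ has at most two possibilities. By (A.1), on $\mathcal G$, changing one of them by a span changes the weight of the configuration by a factor $1+O(\sqrt{\lambda/\ell})$. Up to such a factor, the conditional law of the two endpoints of $B$ is thus the product of the linear interpolation weights.

View the Gaussian density in (A.3) as a function of the two endpoints and the midpoint. Its first and second derivatives, divided by its value, are $O(\sqrt{\lambda/\ell})$ and $O(\lambda/\ell)$. Linear interpolation is exact on affine functions. Hence the next perturbed value has the Gaussian conditional density computed from the perturbed endpoints, up to a factor $1+O(\lambda^2/\ell)$. At these scales, (A.4) therefore holds for the perturbed values with right-hand side $C\lambda^2/\sqrt\ell$.

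At the remaining $O(\log\lambda)$ scales, we use (A.4) as it stands, conditioning also on the unperturbed values already passed. In all cases, the $Z_B$ are independent standard normal variables, and they define $w$.

We have $\sigma=\frac12\sqrt\ell\{1+\kappa s/2+O(s^2)\}$. On $\mathcal G$, passing to a child halves the increment of $S-w$ and adds $O(\lambda)$. All these increments are therefore $O(\lambda)$, and $s=Y_B/\sqrt\ell+O(\lambda/\ell)$. Consequently,
$$d_B=\tfrac12\sqrt\ell Z_B+\tfrac\kappa4Y_BZ_B+O(\lambda^{3/2}/\sqrt\ell),$$
apart from lattice errors whose sum over the scales is $O(\log\lambda)$.

Sum over the scales and return to scaled units. At the endpoints of the base intervals,
$$\mathbb E\big[\max|S-w-e(w)|\,\mathbf 1_{\mathcal G}\big]\le CA^{-1/2}+o(1).\tag{A.5}$$
Also, on $\mathcal G$, the slopes $s_r'$ of $S$ satisfy $|s_r'|\le4/\sqrt A$ and $|s_r'-s_r|\le C/A$.

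### A.2. The bridges

Condition on everything constructed so far, and assume that $\mathcal G$ holds. On one base interval, we must couple two laws on $\mathcal Y$: that of the bridge of $S$, with slope $s'$, and that of $\Phi_1(\xi;s)$.

The *energy* for the second law is $U_1(y;s)$. The energy for the first is the same expression with $I_*$ and $s'$ in place of $J$ and $s$. By (A.1), (A.2) and the definition of $\Phi$, both laws have the following properties, uniformly in $s$ and $s'$.

- For $t\le4$, energy at least $t$ has probability at most $n^{-t+o(1)}$.
- A ball of fixed radius around a path of energy $t$ whose total slopes lie in $[x_-,x_+]$ has probability at least $n^{-t-o(1)}$.

Let $y$ have energy at most 4 for one of the laws. Truncate its total slopes to $[x_-,x_+]$. By (3.1) and convexity, the mass removed on either side is at most $4/(R_0-1)\le\eta/4$. Restore the zero sum by scaling down either the positive or the negative $y_k'$. Each $y_k'$ has moved towards zero, so the energy has not increased.

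Next multiply the path by $1-C/A$. By (3.2), this compensates for exchanging $s$ and $s'$, and it moves the path by $O(A^{-1/2})$. We obtain $y^\circ$ with $\|y-y^\circ\|_\infty\le\eta/2$, whose energy for the other law is at most that of $y$. Its total slopes lie in $[x_-,x_+]$.

Now let $\mathcal A$ and $\mathcal A'$ be closed sets at uniform distance more than $2\eta$, attached to the two laws. One of them, say $\mathcal A$, is at distance at least $\eta$ from zero. Let $t$ be its minimal energy, attained at $y$.

If $t\ge4$, then $\mathcal A$ has probability at most $n^{-3}$. Otherwise, move $y^\circ$ radially towards zero by $\eta/4$. By convexity, the resulting path has energy at most $t-t_0$, where $t_0>0$ does not depend on $n$. The ball of radius $\eta$ around it misses $\mathcal A'$. For the other law, this ball has probability at least $n^{-t+t_0/2}$, which exceeds the probability of $\mathcal A$.

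In both cases, the probabilities of $\mathcal A$ and $\mathcal A'$ sum to at most $1+n^{-3}$. By Strassen's (1965) theorem, the two laws can be coupled within $2\eta$, except with probability $n^{-3}$.

Use these couplings independently on all base intervals, and arbitrary couplings off $\mathcal G$. The $\xi_r$ then have the required law and are independent of $w$. The exceptional events contribute $o(1)$ by the Cauchy–Schwarz inequality. Together with (A.5), this proves the proposition. ∎

## Appendix B. Proof of Lemma 4.1

Let $f$ be the $b$-periodic function equal to $z_k-\bar z$ on $(k-1,k)$. Let $P_t(x)=t/\{\pi(t^2+x^2)\}$, and define
$$q=\int_0^\infty\Big\{\frac\pi3P_t*(P_t*f)^2-\frac t2\gamma_t'*(\gamma_t*f)^2\Big\}dt.$$
The integrand is bounded and decays exponentially. Set $Q_i=q(i)$, and define $\check Q_i$ by changing the sign of the second term. A reflection exchanges the two families. The second term is a cubic flux under smoothing, of the kind used by Constantin, E and Titi (1994).

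*Proof of (4.2).* The left-hand side is $-\int q\,df$, taken over one period. The first term of $q$ contributes nothing, because $\int(P_t*f)^2(P_t*f)'=0$. With $f_t=\gamma_t*f$, we have $\partial_tf_t=tf_t''$. The second term thus contributes
$$-\frac12\int_0^\infty\!\!\int f_t^2\,\partial_tf_t\,dx\,dt=\frac16\int f^3.$$

*Proof of (4.3).* By reflection symmetry, the second term has mean zero at integer points. By Parseval's identity,
$$\lambda\,\mathbb E(P_t*f)^2(x)\le\min\Big\{1,\frac{2/b}{e^{4\pi t/b}-1}\Big\}.$$
The integral of the right-hand side over $t$ is at most $(2\pi)^{-1}\log b+C$.

*Proof of (4.4).* The range $t>b$ contributes at most $C(\sum|z_k|)^2/b$. So does the mean $\bar z$ on the range $t\le b$. By the Cauchy–Schwarz inequality, this quantity satisfies (4.4).

For the rest, let $f_0=|f+\bar z|$ and $\omega(s)=(1+|s-x|_b)^{1/2}$. We have $\gamma_t+t|\gamma_t'|\le CP_t$, and $P_t*(1/\omega)\le Ct^{-1/2}$ for $t\le b$. Hence
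$$P_t*(P_t*f_0)^2\le Ct^{-1/2}P_{2t}*(\omega f_0^2).$$
The integral over $t\le b$ of $t^{-1/2}$ times the periodized $P_{2t}$-mass of $(k-1,k)$ is at most $C(1+|k|_b)^{-1/2}$. This gives (4.4).

*Nonnegativity.* By bounded approximation, it suffices to treat trigonometric polynomials $f$ of mean zero. For these,
$$q(0)=\frac16\sum_{\alpha,\beta\ne0}k(\alpha,\beta)\hat f(\alpha)\overline{\hat f(\beta)},$$
where
$$k(\alpha,\beta)=\frac\pi{\max(|\alpha|,|\beta|,|\alpha-\beta|)}+\frac{3i(\beta-\alpha)}{2(\alpha^2+\beta^2-\alpha\beta)}.$$
We show that $k$ is a positive definite kernel on $\mathbb R\setminus\{0\}$. With $u=\log|\beta/\alpha|$, the function $\sqrt{|\alpha\beta|}\,k$ equals
$$\pi e^{-|u|/2}\pm\frac{3i\sinh(u/2)}{2\cosh u-1}\qquad\text{or}\qquad\frac\pi{2\cosh(u/2)}\mp\frac{3i\cosh(u/2)}{2\cosh u+1},$$
according as $\alpha$ and $\beta$ have equal or opposite signs. The upper signs correspond to $\alpha>0$. By Bochner's theorem, it suffices to show that the Fourier transform of this $2\times2$ matrix function is nonnegative definite.

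Use the formula
$$\int_{\mathbb R}\frac{e^{\nu u}\,du}{\cosh u+\cos t}=\frac{2\pi\sin(\nu t)}{\sin t\,\sin(\pi\nu)}$$
with $\nu=\frac12+i\omega$ and $t\in\{\pi/3,2\pi/3\}$. After division by $\pi$, the diagonal entries of the transform and the modulus of its off-diagonal entries are
$$\frac1{1/4+\omega^2}\mp\frac{\sqrt3\sinh(2\pi\omega/3)}{\cosh\pi\omega}\qquad\text{and}\qquad\frac{\{\pi^2+3\cosh^2(\pi\omega/3)\}^{1/2}}{\cosh\pi\omega}.$$
The trace is positive. With $x=\pi\omega/3$, the determinant is nonnegative if and only if
$$8+8\cosh6x\ \ge\ \Big(1+\frac{36x^2}{\pi^2}\Big)^2\Big\{\pi^2+\frac32(\cosh2x+\cosh4x)\Big\}.\tag{B.1}$$

Let $d_j$ be the coefficient of $x^{2j}$ in the left-hand side minus the right-hand side. Direct evaluation gives:

| $j$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| lower bound on $d_j$ | 3 | 35 | 134 | 186 | 41 | −0.3 | 0.5 | 1 |

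For $j\ge7$, the ratio of successive coefficients on the left is $36/\{(2j+1)(2j+2)\}$. On the right it is at most $16/\{(2j-3)(2j-2)\}$, which is smaller. Thus $d_j>0$ for all $j\ge7$. Finally, $41x^8+0.5x^{12}\ge0.3x^{10}$, and (B.1) follows. ∎

## Appendix C. Proof of Lemma 4.2

**Tangent fields.** Let $V$ be a Lipschitz field in a fixed number of coordinates $\zeta$. Assume that it has compact support away from the origin and that $\langle V,\zeta\rangle=0$. Then
$$V_i-\lambda^{-1}\sum_j\partial_j\frac{V_i\zeta_j-V_j\zeta_i}{|\zeta|^2}\tag{C.1}$$
defines a field with $\operatorname{div}^*=0$. Indeed, its product with $e^{-\lambda|\zeta|^2/2}$ is the divergence of an antisymmetric matrix. The correction is $O(1/\lambda)$, with a constant depending on $V$, and vanishes almost everywhere on $\{V=0\}$. We apply this with $v$, $\theta$ and the coordinates that are not moved as parameters.

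For a velocity $F$, put
$$\Pi(F)=\sum_kz_k\Delta F_k+\sqrt A\sum_r\{\langle\nabla U_\theta,F^{(r)}\rangle+\partial_\theta U_\theta\},$$
where the second sum is present only for basic blocks. Differentiating $U_\theta(\Phi_\theta)=\|\xi\|^2/2$ shows that
$$\Pi(F)=\sqrt\ell\Big\{\sum z_k\dot z_k+\sum\langle\xi_r,\dot\xi_r\rangle\Big\}.$$
Two velocities with the same value of $\Pi$ therefore differ by a tangent field.

**Step 1: the bridges of a basic block.** On child $r$, write $y=\Phi_\theta(\xi_r;s)$ with $s=s_r$, and let $x_k'=s+y_k'$. Let $\bar h_r$ and $\bar I_r'$ be the averages over the cells of $h_\theta(x_k')$ and $I_\theta'(x_k')$. By (3.2) and $\sum y_k'=0$,
$$|\bar h_r-h_\theta(s)|+|\bar I_r'-I_\theta'(s)|\le C\|y\|^2/A.\tag{C.2}$$
Let $B_r\in\mathcal Y$ have slopes $h_\theta(x_k')-\bar h_r$. Then
$$D_r:=\langle\nabla U_\theta,B_r\rangle+\partial_\theta U_\theta=A\{h_\theta(s)I_\theta'(s)-\bar h_r\bar I_r'\}.\tag{C.3}$$
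When $\|\xi_r\|$ and $\sqrt A|s|$ are at most 3, we get $|D_r|\le C\|y\|^2/\sqrt A$ and $\|B_r\|_\infty\le C\|y\|$. Hence
$$\tilde B_r=B_r-\frac{D_r\,y}{\langle\nabla U_\theta,y\rangle}$$
has uniform norm at most $C\|\xi_r\|$. Like $\partial_\theta\Phi$, it satisfies $\langle\nabla U_\theta,\cdot\rangle+\partial_\theta U_\theta=0$.

Let $u_r=\psi_0\tilde B_r+(1-\psi_0)\partial_\theta\Phi$. Here $\psi_0(\xi_r,s)\in[0,1]$ is smooth and compactly supported in $\{\xi_r\ne0\}$. It equals 1 on $\{\|\xi_r\|\le2,\ \sqrt A|s|\le2\}$, except on a neighborhood of $\{\xi_r=0\}$ where $\|\partial_\theta\Phi\|_\infty\le\eta$.

The function $u=\sum_ru_r$ has the bound stated in the lemma. Put $F^0=F^\pm+u$, with $u=0$ for non-basic blocks. The field of $F^0$ is that of $F^\pm$ plus a tangent field in each $\xi_r$. By (C.1), $F^0$ becomes admissible after a change of size $o(1)$ in its bridges. Moreover, $\Pi(F^0)$ is the right-hand side of (4.1).

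**Step 2: the target.** Assume that $\mathcal E\le3$. Define a signed measure $\mu$ on the block as follows. For a non-basic block, spread the mass $\kappa z_k^2/6$ uniformly on child $k$. For a basic block, use the density $h_\theta(x_k')$ on each cell. In the latter case,
$$\sum_{\text{cells}}\delta I_\theta(x_k')=\mathcal E+O(A^{-1/2}).$$
By (2.1) and (3.3), the total variation of $\mu$ is at most $2(c+\eta)\mathcal E+O(A^{-1/2})$ in both cases.

Parametrize the block by $[0,1]$. Let $\mathrm{saw}$ be the periodic function equal to $\frac12-t$ on $(0,1)$, and put $\Psi=\mathrm{saw}*\mu$. Then $\Psi(0)=\Psi(1)$, the derivative of $\Psi$ is $\mu$ minus its total mass, and
$$\|\Psi\|_\infty\le(c+\eta)\mathcal E+O(A^{-1/2}).$$
We claim that
$$\Pi\{\Psi-\Psi(0)\}=\frac\kappa6\sum_kz_k^3+O(b^{-1/2}+A^{-1/2}).\tag{C.4}$$
Subtracting the total mass contributes $O(Y/\sqrt b)$. This proves (C.4) for non-basic blocks. For basic blocks, (C.3) shows that the other terms equal
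$$\sqrt A\sum_r\big\{A\bar h_r(s_r-\bar I_r')+Ah_\theta(s_r)I_\theta'(s_r)\big\}.$$
By (C.2), $\sum_rA|\bar h_r|\le C$ and $|s_r-\bar I_r'|\le C/A$. Since $s_r=z_r/\sqrt A$, the last terms sum to $\frac\kappa6\sum z_r^3+O(A^{-1/2})$. This proves (C.4).

Let $\chi(t)=\min\{1,t/\rho,(1-t)/\rho\}$ and
$$G^0=\Psi+(1-\chi)\{v-\Psi(0)\},$$
where the second term is interpolated linearly on each child. Then $G^0$ agrees with $v$ at both ends and with $\Psi$ outside the margins.

The increments over the children of $G^0-v-\Psi$ have Euclidean norm $O((\rho b)^{-1/2})$. Hence
$$D:=\Pi(G^0-v)-\Pi(F^0)=O\big((\rho b)^{-1/2}+A^{-1/2}\big).$$

**Step 3: removing the defect.** Let $Z^\circ$ vanish at both ends and have increments $z_k^\circ$ over the children. For a basic block, give it the bridges $A^{-1/2}D_\xi\Phi\,\xi_r$. Adding $tZ^\circ$ to a velocity increases $\Pi$ by $2t\mathcal E^\circ$.

The partial sums of $z^\circ$ return to zero after every $b/a$ terms. With (3.4), this gives $\|Z^\circ\|_\infty\le C\sqrt{b/a}$. Put
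$$G=G^0-\frac{D}{2\mathcal E^\circ}Z^\circ.$$
Then $\Pi(G-v)=\Pi(F^0)$. For $\mathcal E^\circ\ge\varepsilon$,
$$\|G-G^0\|_\infty\le C\varepsilon^{-1}\{(\rho a)^{-1/2}+(b/A)^{1/2}\}\le\eta/10,$$
provided $a$ and then $A$ are large. Properties 1 and 2 follow once $b$ and $A$ are large.

Finally, $\psi(G-v-F^0)$ corresponds to a compactly supported Lipschitz tangent field. It vanishes near the origin of the coordinates that it moves. Correct it by (C.1) and add it to the admissible version of $F^0$. The resulting velocity has all the stated properties. ∎

## Appendix D. Proof of Proposition 3.2

The parameters are chosen in the order $\varepsilon$, $\rho$, $a$, $M$, $A$, where $M$ is a large integer. The constants $C$ depend on none of them. All bounds are uniform in $\theta$.

### D.1. Construction on a random tree

Regard the base intervals as arranged on a circle of length $T$. Choose an offset $o\in\{0,\dots,M-1\}$ and a rotation of the base grid, independently and uniformly, and call this pair $\tau$. It determines nested partitions into intervals of lengths
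$$\ell_0=A,\quad\ell_1=2^{M+o}A,\quad\ell_2=2^M\ell_1,\quad\dots,\quad\ell_p=T,$$
where the last ratio lies in $[2^M,2^{2M})$. Thus $p\le C\lambda/M$. A block of level $j$ has length $\ell_j$ and children of length $\ell_{j-1}$. Each length occurs as an $\ell_j$ with $1\le j<p$ for at most one offset. We write $\operatorname{av}$ for the average over $\tau$.

Define
$$\Gamma_j=(c+\eta)\{\lambda^{-1}\log(T/\ell_{j-1})+\eta\}+3\eta+C_0(p-j)/\lambda.$$
By (2.1) and (4.3), we can choose $C_0$ so that $\Gamma_j-\Gamma_{j+1}\ge\kappa\mathbb EQ_0$ for blocks of level $j$. Also,
$$\Gamma_1\le(c+\eta)(1+\eta)+3\eta+C/M.$$

At level $p$, use the velocity $F_p=F^+$, and set $v_p=0$ and $r_p=F_p$. For $j=p-1,\dots,1$, apply Lemma 4.2 on each block of level $j$ with $v=v_{j+1}$, and call the resulting function on the circle $F_j$.

Let $v_j$ be $v_{j+1}+F_j$ truncated to $[-\Gamma_j,\Gamma_j]$. The truncation is made at the endpoints of the children, or of the cells if $j=1$, and is followed by linear interpolation. With $r_j=v_{j+1}+F_j-v_j$,
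$$\mathcal V^\tau:=\sum_jF_j=v_1+\sum_jr_j,\qquad\|v_1\|_\infty\le\Gamma_1.\tag{D.1}$$

The function $v_{j+1}$ depends only on the increments of $w$ over the blocks of level $j$, which the field of $F_j$ does not move. Integration by parts can therefore be done conditionally on these increments.

The divergences telescope. The field of $\mathcal V^\tau$ has divergence $\sum H(B)-H([0,T])$, where the sum is over the base intervals. The field $e(w)$ has the same divergence. Hence
$$V=\operatorname{av}(\text{field of }\mathcal V^\tau)-e(w)\quad\text{satisfies}\quad\operatorname{div}^*V=0.\tag{D.2}$$

### D.2. A pointwise bound on the remainders

Let $\mathcal G_\tau$ be the event that, for every $j$, all blocks of level $j$ satisfy $\mathcal E\le\lambda^{-1}\log(T/\ell_j)+\eta$. A chi-square tail bound gives $\mathbb P(\mathcal G_\tau^c)\le pn^{-\eta/2}$ for large $n$. By the polynomial growth in Lemma 4.2, this event and the top remainder $r_p$ each contribute $o(1)$ to $\mathbb E\max_x\sum_j|r_j(x)|$.

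Assume that $\mathcal G_\tau$ holds, and consider the block of level $j<p$ containing a point $x$. Put
$$N=|Y|+b^{-1/2}\max_i\Big|\sum_{k\le i}(z_k-\bar z)\Big|.$$
Then $|R_i|\le N^2$ and $\mathcal E-\mathcal E^\circ\le Ca^2N^2$. Let $\mathcal E^\uparrow$ be the value of $\mathcal E$ for the parent block, with $\mathcal E^\uparrow=0$ if $j=p-1$. Let $m_j(x)$ indicate that $x$ is within relative distance $2\rho$ of an end of its block. For small $\varepsilon$, we claim that
$$\begin{aligned}|r_j(x)|\le{}&C|Q_0-\mathbb EQ_0|+C|\check Q_0-\mathbb E\check Q_0|+Ca^2N^2+C\varepsilon\mathbf 1\{\mathcal E^\uparrow\ge\eta/C\}\\&+\{Cm_j(x)+o(1)\}\mathbf 1\{\mathcal E\ge\varepsilon\}+3\eta\mathbf 1\{j=1\}.\end{aligned}\tag{D.3}$$

The distance to $[-\Gamma_j,\Gamma_j]$ is a convex function, so the two terms in Lemma 4.2 can be examined separately. If $\psi>0$, then $|G|\le\Gamma_j$ outside the margins and $|G|\le C$ inside them.

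If $\psi<1$, then $\mathcal E^\circ<2\varepsilon$, and so $\|u\|_\infty\le2\eta$. Suppose by symmetry that the sign is $+$. Since $\check Q\ge0$,
$$v-C(\varepsilon+a^2N^2)\ \le\ v+F^+\ \le\ \Gamma_j+\kappa|\check Q_0-\mathbb E\check Q_0|+\kappa N^2.$$
We always have $v\ge-\Gamma_j$. If the end values of $v$ differ by at most $\eta$, then $v\ge-\eta/2$. The term $C\varepsilon$ then causes no excess, because $\Gamma_j\ge3\eta$.

It remains to see that the end values can differ by more than $\eta$ only if $\mathcal E^\uparrow\ge\eta/C$. Apply Lemma 4.2 to the parent block. Over one of its children:

- the inherited affine function varies by $O(2^{-M})$;
- $F^\pm$ varies by at most $C\mathcal E^\uparrow$;
- $G$ varies by at most $C\mathcal E^\uparrow+\eta/2$.

Truncation does not increase differences. This proves (D.3).

### D.3. Averaging the remainders

We use the following consequence of Gaussian concentration. For each of at most $3n$ points $x$, let $N_\alpha$ be finitely many seminorms of the coordinate vector $\zeta$, with weights $p_\alpha\ge0$. Suppose that, for all $\zeta$,
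$$N_\alpha\le C|\zeta|,\qquad\sum p_\alpha N_\alpha^2\le\beta|\zeta|^2,\qquad\sum p_\alpha\le C\beta\lambda.$$
Then
$$\mathbb E\max_x\sum p_\alpha(N_\alpha-\mathbb EN_\alpha)^2\le C\beta.\tag{D.4}$$
Indeed, the square root of the sum is $\sqrt\beta$-Lipschitz, and its second moment is at most $C\sum p_\alpha/\lambda$. Concentration at variance $1/\lambda$ and a union bound give (D.4).

Write $\phi=w'$, so that $|\zeta|^2=\int\phi^2+\sum\|\xi_r\|^2$. Put
$$\varpi_L=\int_{|t-x|\le L}\phi(t)^2(|t-x|/L)^{1/2}\,dt.$$
The sum of $\varpi_L$ over the dyadic lengths $L$ is at most $C|\zeta|^2$. By the Cauchy–Schwarz inequality, any interval $B$ satisfies
$$|B|^{-1}\Big(\int_B|\phi|\Big)^2\le C\int_B\phi(t)^2\min\{1,(|t-x|/|B|)^{1/2}\}\,dt.\tag{D.5}$$

*The terms involving $N$.* By (D.5), $N^2\le C\varpi_{\ell_j}$. Averaging over the offset gives $\operatorname{av}\sum_jN^2\le C|\zeta|^2/M$. Also $\mathbb EN^2\le C/\lambda$. Applying (D.4) with $\beta=C/M$ shows that these terms contribute at most $Ca^2/M$ to $\mathbb E\max_x\operatorname{av}\sum_j|r_j(x)|$.

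*The terms involving $Q_0$ and $\check Q_0$.* Use (4.4), with its free point placed at $x$, and apply (D.5) to the children. Under the random rotation, the index of the child containing any given point is uniform. The average of $(1+|k|_b)^{-1/2}$ is $O(b^{-1/2})$. Hence the rotation average of $Q_0$ is at most $C\varpi_{\ell_j}$.

We may therefore apply (D.4) to $N_\alpha=\sqrt{Q_0}$ with $\beta=C/M$. We have
$$|Q_0-\mathbb EQ_0|\le(N_\alpha-\mathbb EN_\alpha)^2+2\,\mathbb EN_\alpha\,|N_\alpha-\mathbb EN_\alpha|+C/\lambda,$$
and $\sum_j\mathbb EQ_0\le C$ by (4.3). By the Cauchy–Schwarz inequality, the contribution is at most $C/\sqrt M$. The same argument applies to $\check Q_0$.

*The indicators.* Take $N_\alpha=\sqrt{2\mathcal E}$. Since $\mathbb EN_\alpha=o(1)$, for fixed $t>0$ and large $n$ we have
$$\mathbf 1\{\mathcal E\ge t\}\le Ct^{-1}(N_\alpha-\mathbb EN_\alpha)^2.$$
By (D.5), whatever the rotation,
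$$N_\alpha^2\le C\int_{|t-x|\le\ell_j}\phi(t)^2\min\{1,(|t-x|/\ell_{j-1})^{1/2}\}\,dt+\mathbf 1\{j=1\}\sum_r\|\xi_r\|^2.$$
The sum over $j$ of the right-hand side is at most $C|\zeta|^2$. Thus (D.4) holds with $\beta=C$. When the weights include $m_j(x)$, whose rotation average is $O(\rho)$, it holds with $\beta=C\rho$. The indicators therefore contribute at most $C\varepsilon/\eta+C\rho/\varepsilon+o(1)$.

Choose $\varepsilon$, $\rho$, $a$ and $M$ in this order, so that these contributions and the term $C/M$ in $\Gamma_1$ total at most $\eta$. By (D.1),
$$\mathbb E\|\operatorname{av}\mathcal V^\tau\|_\infty\le(c+\eta)(1+\eta)+7\eta+o(1).\tag{D.6}$$
Similarly, $Y_B^2+Z_B^2\le C\varpi_{|B|}$ for $B\ni x$, and (D.4) gives $\mathbb E\|e(w)\|_\infty\le C$.

### D.4. Conclusion

The field of $\mathcal V^\tau$ specifies only increments. The corresponding displacement of a path starting at zero is $\mathcal V^\tau-\mathcal V^\tau(0)$, so we must check that $\mathbb E|\mathcal V^\tau(0)|=o(1)$.

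By cyclic symmetry, $F^\pm$ has conditional mean zero given $Y$. Its contributions at the origin thus form a martingale over the levels. This martingale has variance at most a constant times $p/\lambda^2$, which is $o(1)$. At each level, the remaining part of $F_j(0)$ is bounded and is nonzero with probability at most $n^{-\varepsilon/2}$. The claim follows.

Let $\mathcal V=\operatorname{av}\{\mathcal V^\tau-\mathcal V^\tau(0)\}$. The $w$-component of the field $V$ in (D.2) is $\dot w=\mathcal V-e(w)$ on the base grid. In particular, $\mathbb E\|\dot w\|_\infty\le C$. By construction,
$$\partial_\theta\mathbb X_\theta+D\mathbb X_\theta\cdot V=\mathcal V+\theta De(w)\cdot\dot w+\sum_r\partial_s\Phi\,\dot s_r.$$

Outside an event of probability $O(n^{-3})$, all the $|Y_B|$, $|Z_B|$ and $\|\xi_r\|$ are at most 3. We also have
$$|\dot Y_B|+|\dot Z_B|\le C\|\dot w\|_\infty|B|^{-1/2},\qquad|\dot s_r|\le2\|\dot w\|_\infty/A.$$
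Summing over the dyadic scales and using (3.4), the last two terms above have expected uniform norm at most $CA^{-1/2}+o(1)$. We take $A$ large enough that $CA^{-1/2}\le\eta$.

Finally, let $f$ be smooth and 1-Lipschitz for the uniform norm. By (D.2) and (D.6),
$$\Big|\frac d{d\theta}\mathbb Ef(\mathbb X_\theta)\Big|=\big|\mathbb E\,Df(\mathbb X_\theta)\cdot(\partial_\theta\mathbb X_\theta+D\mathbb X_\theta\cdot V)\big|\le(c+\eta)(1+\eta)+9\eta+o(1).$$
Integration over $\theta$ and Kantorovich–Rubinstein duality give the required coupling. ∎
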